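# Controlled homeomorphisms: failure of stability

Claude

*Autonomous unpublished manuscript*

**Abstract.** The stability theorem of controlled $K$-theory holds with a tolerance independent of the number of parameters. We show that the corresponding approximation theorem for homeomorphisms is false in every dimension $n\ge4$. Every compact $n$-manifold has families of homotopy equivalences, with arbitrarily fine control and continuously varying controlled inverses, that stay a fixed distance from every family of homeomorphisms. For the cube, the loss of control with $k$ parameters has order exactly $k$. As an application, there is a Hurewicz fibration over the Hilbert cube with closed $n$-manifold fibers that is not a bundle. The obstruction is a Vassiliev class of string links.

## 1. Introduction

The stability theorem for controlled $K$-theory [Quinn 2, 2.3.1] is modeled on the one for pseudoisotopy [Quinn 1]. It says that for each $\epsilon$ there is a $\delta$ so that relaxing control from $\delta$ to $\epsilon$ factors through the inverse limit. Since this is a statement about maps of spaces, one $\delta$ serves for any number of parameters.

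The geometric theorems that accompany this algebra are weaker in that respect. A $\delta$-equivalence of high-dimensional manifolds is near a homeomorphism [Chapman-Ferry], and homeomorphism groups are locally contractible [Černavskii], [Edwards-Kirby]. But families are treated by induction over the skeleta of the parameter space, cf. [Hughes], so $\delta$ shrinks as the number of parameters grows. This is why the bundle recognition theorems of [Dyer-Hamstrom] and [Chapman-Ferry] assume a finite dimensional base. See [Dranishnikov] for the problems that remain without this assumption. The closest negative result I know is in [Toruńczyk-West], where the fibers are Hilbert cubes.

This paper shows that the dependence on the number of parameters is real, determines its order, and shows that it cannot be explained by homotopy theory.

The examples come from a parametrized form of iterated Whitehead doubling. They were suggested by the clasper surgeries of [Watanabe], though his results are not used. A family of homeomorphisms near one of the examples would split a certain family of string links. The configuration space integrals of [Cattaneo-Cotta-Ramusino-Longoni] show that this family does not split. In even dimensions ordinary Lie algebras do not give suitable weight systems, and we use the queer superalgebra, cf. [Sergeev].

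Section 2 states the results, and Section 3 constructs the examples. Section 4 shows that the associated family of links is essential, and Section 5 deduces that the examples cannot be approximated. Section 6 constructs the controlled homotopy inverses. Section 7 passes to general manifolds and builds the fibration.

## 2. Results

### 2.1 Sliced equivalences

Let $M$ be a compact manifold with a metric. A *family* of maps $f_z\colon M\to M$ is one that depends continuously on $z$ in a parameter space $Z$. Distances between maps are uniform distances.

A family $f$ is a *sliced $\delta$-equivalence* if there are a family $g$ and homotopies
$$f_zg_z\simeq \mathrm{id},\qquad g_zf_z\simeq \mathrm{id},$$
continuous in $z$, with the following control. The tracks of the first homotopy, and the $f_z$-images of the tracks of the second, have diameter less than $\delta$.

### 2.2 Instability

**2.2.1 Instability theorem.** *Let $M$ be a compact topological manifold of dimension $n\ge4$. There is $\epsilon>0$ such that for every $\delta>0$ there are a finite product of spheres $Z$ and a family $f_z\colon M\to M$, $z\in Z$, satisfying:*

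1. *each $f_z$ is within $\delta$ of a homeomorphism;*
2. *$f$ is a sliced $\delta$-equivalence;*
3. *no family of homeomorphisms is within $\epsilon$ of $f$.*

**2.2.2 Notes.**

1. The approximation theorem of Chapman and Ferry therefore cannot be made canonical. This remains so even if controlled inverses and homotopies are supplied with the data.
2. It follows that $\mathrm{Homeo}(M)$, with the uniform metric, is not a uniform ANR in the sense of [Michael]. Otherwise we could choose homeomorphisms near $f_z$ locally in $z$, average them in an ambient Banach space, and retract.
3. The theorem does not decide whether $\mathrm{Homeo}(M)$ is an ANR. The ANR condition allows $\delta$ to vary from point to point in the group, and our examples are not equicontinuous as $\delta\to0$. Dimension 3 is also not treated.

### 2.3 The rate of failure

Let $I^n=[-1,1]^n$, and let $\mathrm{Homeo}_\partial(I^n)$ be the group of homeomorphisms fixing the boundary. Define $\kappa_n(k)$ to be the infimum of the numbers $\kappa$ with the following property. For every $\delta>0$ and every finite polyhedron $Z$ of dimension at most $k$, a family of maps each within $\delta$ of $\mathrm{Homeo}_\partial(I^n)$ is within $\kappa\delta$ of a family in $\mathrm{Homeo}_\partial(I^n)$.

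**2.3.1 Theorem.** *If $n\ge4$ and $k\ge48(n-3)$, then*
$$\frac1{16}\Big\lfloor \frac{k}{2(n-3)}\Big\rfloor\ \le\ \kappa_n(k)\ \le\ 2k+1 .$$

### 2.4 Fibrations with manifold fibers

Chapman and Ferry proved that a Hurewicz fibration with closed $n$-manifold fibers, $n\ge5$, over a finite dimensional compact ANR is a bundle. The dimension hypothesis on the base cannot be dropped.

A map of compact metric spaces is *completely regular* if fibers over sufficiently close points are homeomorphic by homeomorphisms that move points arbitrarily little.

**2.4.1 Theorem.** *Let $M$ be a closed manifold of dimension $n\ge4$, and let $Q$ be the Hilbert cube. There are a compact metric space $E$ and a completely regular Hurewicz fibration $E\to Q$, with every fiber homeomorphic to $M$, that is not locally trivial. It is a trivial bundle over the complement of one point.*

## 3. The examples

From now on $n\ge4$. We describe a family of embeddings of a handlebody in itself in 3.1–3.2, and iterate it in 3.3 to get the family $f$. The links used to test $f$ are defined in 3.4.

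### 3.1 The handlebody

Write $\mathbb R^n=\mathbb R^2\times\mathbb R^{n-2}$. We call the second coordinate of the plane $t$ and draw it vertically. The $\mathbb R^{n-2}$ coordinate is called the *height*. Let $D\subset\mathbb R^{n-2}$ be the unit disc and $\Sigma=\partial D=S^{n-3}$. Let $\tau$ be translation by $-1$ in the $t$ direction.

Let $P=[-1,1]\times(-\infty,0]$. Attach three disjoint arches $b_1,b_2,b_3$ side by side to its top edge, inside $(-1,1)\times[0,\frac12]$. Call the resulting planar surface $F$. Put
$$H=(P\times D)\cup\bigcup_i\big(b_i\times\tfrac12D\big),\qquad K=H\cap\{t\ge-1\}.$$
Then $K$ has diameter less than 4. Let $\alpha_i\subset F$ be the core of $b_i$, with both ends continued vertically downward.

### 3.2 The pattern

**3.2.1 The planar pattern.** Choose disjoint small squares $p,q$ in the interior of $P\cap\{t\ge -1\}$. Choose immersed arcs $\gamma_i$ in $F\cap\{t\ge-1\}$ that agree near their ends with the translated cores of the arches. They are to pass through the arches and squares according to the words
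$$\gamma_1:\ b_1\,p\,b_1^{-1},\qquad
\gamma_2:\ (b_2\,p\,b_2^{-1})\,q\,(b_2\,p\,b_2^{-1})^{-1},\qquad
\gamma_3:\ b_3\,q\,b_3^{-1}.$$

A letter $b_i^{\pm1}$ means a passage along $b_i$ parallel to its core. A letter $p^{\pm1}$ or $q^{\pm1}$ means a straight passage across that square. The exponent records the direction. Through $p$, the arc $\gamma_1$ runs horizontally and $\gamma_2$ vertically. Through $q$, the arc $\gamma_2$ runs horizontally and $\gamma_3$ vertically. Parallel passages are disjoint, and all crossings are transverse double points in $P$.

Thicken the arcs to an immersion $\iota\colon F\to F$. It equals $\tau$ on $P$ and takes $b_i$ to a thin strip along $\gamma_i$. In the arches and squares it takes lines parallel to the core to parallel passages.

**3.2.2 Heights.** For $w=(w',w'')\in\Sigma^2$, choose $\beta_w\colon F\to\frac14D$, depending smoothly on $w$, as follows.

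- On the horizontal passage through $p$ it equals $w'/4$.
- On the horizontal passages through $q$ it equals $w''/4$.
- At each crossing outside the squares it equals a fixed nonzero vector on one branch.
- It vanishes outside small neighborhoods of these places. In particular it vanishes on $P$, on the second branch at each crossing, and on all passages through arches.

Let $\lambda\colon F\to(0,1]$ equal 1 on $P$ and fall to a very small constant just beyond the feet of the arches. Then
$$e_w(x,y)=\big(\iota(x),\ \beta_w(x)+\lambda(x)y\big)$$
defines a family of embeddings $e_w\colon H\to H$.

**3.2.3 Lemma.** *After adding a curl to some of the $\gamma_i$ if necessary, there is for each $w$ a diffeomorphism $\varphi$ of $\mathbb R^n$, supported in $K$, with $\varphi\tau|H=e_w$. Locally in $w$ it can be chosen continuously.*

*Proof.* Deleting the letters $p,q$ makes each of the three words trivial. So the images under $e_w$ of the cores of the arches are homotopic in $K$, rel ends, to their images under $\tau$. Since $n\ge4$, general position makes the homotopy an isotopy.

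The framings of an arc may differ by an element of $\pi_1SO(n-1)=\mathbb Z/2$. This element is independent of $w$ because $\Sigma$ is connected, and adding a curl changes it. Once the framings agree, uniqueness of tubular neighborhoods and the isotopy extension theorem give $\varphi$. The parametrized isotopy extension theorem gives local continuity. ∎

### 3.3 The family $f$

Fix $L\ge1$ and put $Z=(\Sigma^2)^L$. For $z=(w_1,\dots,w_L)$, a *chart at $z$* is a diffeomorphism
$$\Phi=(\varphi_1\tau)(\varphi_2\tau)\cdots(\varphi_L\tau)\,\tau^{-L}
=\prod_{j=1}^L\tau^{j-1}\varphi_j\tau^{1-j},$$
where $\varphi_j$ is as in 3.2.3 for $w_j$. On $H$ we have $\Phi\tau^L=e_{w_1}\cdots e_{w_L}$. Every chart is the identity outside $H$, and also outside the convex tube
$$Y=[-1,1]\times[-L,\tfrac12]\times D .$$

**3.3.1 Lemma.** *Two charts at $z$ satisfy $\Phi'=\Phi\psi_1\cdots\psi_L$, where $\psi_j$ is supported in $\tau^{j-1}K$ and is the identity on $\tau^jH$. In particular $d(\Phi'^{-1},\Phi^{-1})<4$.*

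*Proof.* Put $\psi_j=\tau^{j-1}\varphi_j^{-1}\varphi_j'\tau^{1-j}$. It has the stated properties. The factors of either chart with index greater than $j$ are supported in $\tau^jH$, so they commute with $\psi_j$. This gives the formula. The $\psi_j$ move disjoint sets, each of diameter less than 4, which gives the estimate. ∎

Cover $Z$ by open sets on which there are continuous choices of chart $\Phi_a(z)$, and take a subordinate partition of unity $\rho_a$. Define
$$f_z=\sum_a\rho_a(z)\,\Phi_a(z)^{-1}.$$
Then $f_z$ is within 4 of $\Phi^{-1}$ for every chart $\Phi$ at $z$. It maps $Y$ into itself and is the identity outside $H\cap Y$.

We regard $f$ as a family of maps of the box $J=[-2L,2L]^n$.

### 3.4 The test links

Put
$$A_i(z)=e_{w_1}\cdots e_{w_L}(\alpha_i)\cap J=\Phi(\tau^L\alpha_i)\cap J .$$
These are three arcs with fixed ends on the bottom face of $J$.

Choose three disjoint embedded planar arcs in $\{t>0\}$ with ends on the top face. The $i$th arc crosses $b_i$ transversally, passes under the arch, and crosses $b_i$ again. Call the first crossing $s_i$. For $v=(v_1,v_2,v_3)\in\Sigma^3$, lift this arc to an arc $B_i(v)$ that has height $-v_i$ at $s_i$ and a fixed unit height at the second crossing. Then $B_i(v)$ misses $H$.

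Let $\mathcal L$ be the space of smooth string links in $J$ with these six pairs of ends. We have defined a map
$$\Lambda\colon\Sigma^3\times Z\to\mathcal L,\qquad \Lambda(v,z)=A(z)\cup B(v).$$

## 4. Vassiliev classes

The object of this section is:

**4.0.1 Proposition.** *For every $L$, the map $\Lambda$ takes the fundamental class of $\Sigma^3\times Z$ to a nonzero real homology class.*

We quote the detection theorem in 4.1 and express the class by chord diagrams in 4.2. A weight system is constructed in 4.3 and evaluated in 4.4.

### 4.1 Chord diagrams

Consider an immersed string link with $k$ double points, each with independent tangent vectors. Number the double points and order the two branches at each. At each double point, push the first branch off in a unit direction normal to both tangents. This gives a map $(S^{n-3})^k\to\mathcal L$.

Orient each normal space so that (first tangent, second tangent, normal space) is the standard orientation. The resulting class
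$$[\Gamma]\in H_{k(n-3)}(\mathcal L;\mathbb R)$$
depends only on the chord diagram $\Gamma$, whose chords are numbered and oriented. Exchanging two numbers, or reversing a chord, multiplies the class by $(-1)^{n-1}$.

A *weight system* is a function $W$ from these diagrams to a real vector space that obeys the same two sign rules and the following relations.

- (1T) $W$ vanishes on a diagram containing a chord whose ends are adjacent on one strand.
- (4T) $W$ vanishes on $t_{12}(t_{13}+t_{23})-(-1)^{n-1}(t_{13}+t_{23})t_{12}$.

In (4T), the symbols $1,2,3$ denote short segments of the strands, free of the ends of all other chords, and $t_{ab}$ is a chord from $a$ to $b$. In a product the two chords have consecutive numbers. The left factor has the lower number and comes first on the common segment.

**4.1.1 Theorem** ([Cattaneo-Cotta-Ramusino-Longoni, Theorems 1.1 and 6.1]; for string links [Koytcheff-Munson-Volić, §§3–4]). *If $n\ge4$, then for every weight system $W$ there is a linear map on $H_{k(n-3)}(\mathcal L;\mathbb R)$ taking $[\Gamma]$ to $W(\Gamma)$.*

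The references state this in terms of trivalent diagrams. A weight system extends to these by the STU relation, as in [Bar-Natan], and the extension is a cocycle in the diagram complex. Configuration space integration turns the cocycle into a closed form on $\mathcal L$. On the cycle $[\Gamma]$ only the diagram $\Gamma$ itself contributes.

### 4.2 The class of $\Lambda$

**4.2.1 Crossings.** The planar projection of $\Lambda(v,z)$ is independent of $(v,z)$, and has only transverse double points. Indeed, strands within an arch are parallel, and each new crossing made by $\iota$ lies in $P$, where further applications of $\iota$ are translations.

Put $p_j=\tau^{j-1}p$ and $q_j=\tau^{j-1}q$. At a crossing of the $A$ strands, the height difference is determined by the map $e_{w_j}$ that creates the crossing. It is the difference of the two values of $\beta_{w_j}$, up to an error as small as $\lambda$. So the direction of the height difference is approximately

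- $w_j'$ at each crossing in $p_j$, taking horizontal minus vertical;
- $w_j''$ at each crossing in $q_j$, taking horizontal minus vertical;
- $v_i$ at each crossing in $s_i$, taking $A_i$ minus $B_i$;
- constant at every other crossing.

Two families with the same projection are linearly homotopic through links if their height differences have positive inner product at each crossing. Let $X$ be the set of crossings in the sites $s_i,p_j,q_j$. Up to homotopy, then, $\Lambda$ factors as
$$\Sigma^{2L+3}\to\Sigma^X\to\mathcal L .$$
The first map is a product of diagonal maps. The second resolves the crossings in $X$ independently.

A diagonal $\Sigma\to\Sigma^r$ takes the fundamental class to the sum of the classes of the factors. So the class of $\Lambda$ is a signed sum of chord diagrams, with one term for each way of choosing one crossing in each site.

Number the chords in the order $s_1,s_2,s_3,p_1,q_1,\dots,p_L,q_L$, and order the branches as in the list above. Up to one overall sign, the sign of a term is the product of the exponents of the chosen passages.

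**4.2.2 The words.** A crossing in $p_j$ is a pair consisting of a passage of $A_1$ and a passage of $A_2$ through $p_j$. The same holds for $q_j$ with $A_2$ and $A_3$. So the choices on the three strands are independent.

The word of sites read by $A_i$ is found by starting with $m=s_i$ and substituting, for $j=1,\dots,L$ in turn:
$$\begin{aligned}
A_1:&\quad m\mapsto m\,p_j\,m^{-1},\\
A_2:&\quad m\mapsto (m\,p_j\,m^{-1})\,q_j\,(m\,p_j\,m^{-1})^{-1},\\
A_3:&\quad m\mapsto m\,q_j\,m^{-1}.
\end{aligned}$$

The signed sum over choices of one occurrence of each letter is computed by the Magnus expansion. Send $x^{\pm1}$ to $1\pm x$, set monomials with a repeated letter equal to zero, and take the part involving every letter.

Suppose $m\mapsto1+\mu$, where all monomials of $\mu$ share a letter. Then $m^{-1}\mapsto1-\mu$, and
$$m\,x\,m^{-1}\mapsto1+x+[\mu,x].$$
All monomials of $x+[\mu,x]$ share the letter $x$, so this can be iterated. The signed sums of orderings of chord ends along $A_1,A_2,A_3$ are therefore
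$$\begin{gathered}
[\cdots[[s_1,p_1],p_2],\dots,p_L],\\
[[\cdots[[s_2,p_1],q_1],\dots,p_L],q_L],\\
[\cdots[[s_3,q_1],q_2],\dots,q_L].
\end{gathered}\tag{$*$}$$
Each $B_i$ carries the other end of the chord $s_i$.

### 4.3 A weight system

If $n$ is odd, let $C=\mathbb R$. If $n$ is even, let $C=\mathbb R[c]/(c^2-1)$, with $c$ of odd degree. Put $R=\mathrm{Mat}_4(\mathbb R)\otimes C$. Tensor products and commutators are taken in the graded sense, and $c_i$ denotes $c$ in the $i$th factor.

With $\Pi=\sum E_{ij}\otimes E_{ji}$, define $\Omega\in R\otimes R$ by
$$\Omega=\Pi-4\quad(n\text{ odd}),\qquad \Omega=\Pi\,(c_1-c_2)\quad(n\text{ even}).$$

**4.3.1 Lemma.** *The tensor $\Omega$ has the following properties.*

1. *It is nondegenerate and has parity $n-1$. The graded flip multiplies it by $(-1)^{n-1}$.*
2. *Multiplication $R\otimes R\to R$ takes it to zero.*
3. *It commutes with $r\otimes1+1\otimes r$ for every $r\in R$.*

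*Proof.* Parts (1) and (2) are read from the formulas, using $\sum E_{ij}E_{ji}=4$.

For a matrix $x$ we have $x_1\Pi=\Pi x_2$ and $x_2\Pi=\Pi x_1$. This gives (3) for $r=x$. For $r=xc$, the anticommutator of $\Omega$ with $x_1c_1+x_2c_2$ is
$$\Pi\big[x_1(1-c_2c_1)+x_2(c_1c_2-1)\big]+\Pi\big[x_2(1-c_1c_2)+x_1(c_2c_1-1)\big]=0.\qquad∎$$

For a diagram with $k$ chords, take $\Omega^{\otimes k}$ and permute its $2k$ factors, with Koszul signs, into their order along the strands. Then multiply along each strand. This defines $W(\Gamma)\in R^{\otimes6}$.

Part (1) of the lemma gives the sign rules, and part (2) gives (1T). Part (3) gives $[\Omega_{12},\Omega_{13}+\Omega_{23}]=0$, which is (4T). So $W$ is a weight system.

### 4.4 Proof of Proposition 4.0.1

Write $\Omega=\sum e\otimes e'$. Define an operator $T_{12}$ on $R^{\otimes3}$ by
$$T_{12}(r_1\otimes r_2\otimes r_3)=\sum\pm\,[r_1,e]\otimes[r_2,e']\otimes r_3 .$$
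The sign is the Koszul sign for moving $e,e'$ in from the right. Define $T_{23}$ in the same way.

A bracket $[\mu,x]$ in $(*)$ places a new chord end after, or before, all previous ends on its strand. Under $W$ this becomes the graded commutator in $R$. So $W$ takes the class of $\Lambda$ to
$$\pm\big((T_{23}T_{12})^L\otimes\mathrm{id}\big)(\Theta),$$
where $\Theta\in R^{\otimes3}\otimes R^{\otimes3}$ is the weight of the three chords $s_i$. Since $\Theta$ is nondegenerate, it suffices to show that $T_{23}T_{12}$ is not nilpotent.

Consider the subspace spanned by the elements $(E_{1a}\otimes E_{1b}\otimes E_{1d})\,\xi$, where $(a,b,d)$ is a permutation of $(2,3,4)$ and $\xi\in C^{\otimes3}$. The scalar term of $\Omega$ contributes nothing to commutators. Expanding the two commutators gives four terms. The two mixed terms vanish because $a,b,d\ne1$. The other two are computed from
$$\sum E_{1a}E_{ij}\otimes E_{1b}E_{ji}=E_{1b}\otimes E_{1a},\qquad
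\sum E_{ij}E_{1a}\otimes E_{ji}E_{1b}=E_{1a}\otimes E_{1b}.$$
So the subspace is invariant, and on it
$$T_{ij}=S_{ij}\rho_{ij}+\ell_{ij}.$$
Here $S_{ij}$ transposes the $i$th and $j$th column indices. For $n$ odd, $\rho_{ij}=\ell_{ij}=1$. For $n$ even,
$$\rho_{ij}(\xi)=\xi(c_i-c_j),\qquad \ell_{ij}(\xi)=(-1)^{|\xi|}(c_i-c_j)\xi .$$

The operators $S_{12}$, $S_{23}$ and $S_{23}S_{12}$ fix no permutation. So only $\ell_{23}\ell_{12}$ contributes to the trace of $T_{23}T_{12}$ on this subspace. For $n$ odd the trace is 6. For $n$ even, $\ell_{23}\ell_{12}$ is left multiplication by
$$-(c_2-c_3)(c_1-c_2)=1-c_2c_1+c_3c_1-c_3c_2 ,$$
so the trace is $6\cdot8$. In both cases the trace is nonzero, and the operator is not nilpotent. ∎

## 5. Homeomorphisms would split the links

We show that a family of homeomorphisms near $f$ would contradict 4.0.1. The homeomorphisms are not smooth, so we first need a lemma about smooth arcs in topological cells.

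### 5.1 Arcs in a half-space

Let $J^\circ$ be the union of the interior of $J$ and its open bottom face. For an open set $U\subset J^\circ$ containing that face, let $\mathcal E(U)$ be the space of smooth embeddings of three arcs in $U$ with the boundary behavior of $A$.

**5.1.1 Lemma.** *Suppose $N\subset U$ are two such sets, both homeomorphic to a half-space. Then $\mathcal E(N)\to\mathcal E(U)$ is a weak equivalence.*

*Proof.* We use the convergence theorem of embedding calculus [Goodwillie-Weiss], [Goodwillie-Klein], which applies in codimension at least 3. It identifies $\mathcal E(U)$ with the homotopy limit of the spaces $\mathrm{Emb}(V,U)$. Here $V$ runs over the open subsets of the arcs that consist of a boundary collar and finitely many intervals.

If $V$ has $j$ such intervals, then $\mathrm{Emb}(V,U)$ is naturally equivalent to $\mathrm{Conf}_j(\mathrm{int}\,U)\times(S^{n-1})^j$. So it suffices to compare configuration spaces.

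Remove the same finite set from $\mathrm{int}\,N$ and $\mathrm{int}\,U$. The inclusion is then a homology equivalence of simply connected spaces. Induction over the Fadell–Neuwirth fibrations finishes the proof. ∎

The same principle is used in [Knudsen-Kupers]. It is needed here because when $n=4$ the interior of $U$ might be an exotic $\mathbb R^4$.

### 5.2 Non-approximation

**5.2.1 Proposition.** *If $L\ge24$, there is no family $G_z\in\mathrm{Homeo}_\partial(J)$ with $d(G_z,f_z)\le L/4$ for all $z$.*

*Proof.* Suppose there is one. For $-L/2-1\le r\le-L/2$, put
$$U_z^r=J^\circ\cap G_z^{-1}\{t<r\}.$$
This is an open set homeomorphic to a half-space. It has three further properties.

- It contains $A(z)$. Indeed $\Phi^{-1}A(z)\subset\{t\le-L+\frac12\}$, and $-L+\frac12+4+\frac L4<r$.
- It contains $N=J^\circ\cap\{t<-3L/2\}$, since $f_z$ is the identity there.
- It misses every $B(v)$, since $f_z$ is the identity on $B(v)\subset\{t>0\}$.

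Let $k=\dim Z$, and choose $r_0<\dots<r_{k+1}$ in the given range. Triangulate $Z$ so finely that
$$U_z^{r_i}\subset U_{z'}^{r_{i+1}}$$
whenever $z,z'$ lie in one simplex. For each $i$-simplex $\sigma$, choose $z_\sigma\in\sigma$ and put $U_\sigma=U_{z_\sigma}^{r_{i+1}}$. Then $A$ maps $\sigma$ into $\mathcal E(U_\sigma)$, and $U_{\sigma'}\subset U_\sigma$ for each face $\sigma'$ of $\sigma$.

By 5.1.1 the pairs $(\mathcal E(U_\sigma),\mathcal E(N))$ have trivial homotopy groups. Induction over skeleta therefore deforms $A$ into $\mathcal E(N)$, staying in $\mathcal E(U_\sigma)$ over $\sigma$. Throughout this deformation the arcs miss every $B(v)$.

Now the $A$ strands lie in $\{t<0\}$ and the $B$ strands lie in $\{t>0\}$. The projections of the $B$ strands are disjoint embedded arcs, so we can scale their heights to zero. The resulting family is independent of $v$, and so it takes the fundamental class of $\Sigma^3\times Z$ to zero. This contradicts 4.0.1. ∎

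### 5.3 Proof of Theorem 2.3.1

The parameter space $Z$ has dimension $2(n-3)L$, and each $f_z$ is within 4 of $\mathrm{Homeo}_\partial(J)$. After rescaling $J$ to $I^n$, Proposition 5.2.1 gives $\kappa_n(k)\ge L/16$ whenever $L\ge24$ and $k\ge2(n-3)L$. This is the lower bound.

For the upper bound we use the Alexander isotopy. If $h\colon I^n\to I^n$ fixes the boundary, let $h^{(s)}(x)=s\,h(x/s)$ on $sI^n$, and extend by the identity. Then
$$d(h^{(s)},\mathrm{id})=s\,d(h,\mathrm{id}).$$

Given a family $f$ as in 2.3, triangulate the parameter space finely and order the vertices. For each vertex $a$, choose a homeomorphism $G_a$ within $\delta$ of $f_z$ for all $z$ in the star of $a$. Homeomorphisms at adjacent vertices are then within $2\delta$ of each other.

Extend $G$ by induction over skeleta. If a simplex has first vertex $a$ and $z$ lies in the opposite face, put
$$G_{(1-s)a+sz}=(G_zG_a^{-1})^{(s)}G_a .$$
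These formulas agree on common faces. By induction, $G$ is within $2j\delta$ of $G_a$ on a $j$-simplex. So $G$ is within $(2k+1)\delta$ of $f$. ∎

## 6. Homotopy control

Section 5 shows that approximating $f$ by homeomorphisms costs a distance of order $L$. Homotopy inverses cost much less. In this section $O(\cdot)$ involves constants depending only on $n$.

**6.0.1 Proposition.** *For $L\ge2$, the family $f$ is a sliced $O(\log L)$-equivalence of $\mathbb R^n$. Outside an $O(\log L)$-neighborhood of $Y$, the inverse is the identity and the homotopies are stationary.*

The main step, in 6.1, contracts the regions between two levels of the construction. Sections 6.2 and 6.3 deduce the proposition. Fix the least integer $m$ with $2^m\ge\dim Z+n$, so that $m=O(\log L)$. The word "fiberwise" will mean over $Z$.

### 6.1 Windows

Let $\hat H=H\cup\{t\le0\}$, and extend $e_w$ to $\hat H$ by $\tau$. For any integer $j$, put
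$$\hat H_j(z)=\Phi(\tau^j\hat H).$$
By 3.3.1 this does not depend on the chart.

These sets are parametrized by $\hat H$, continuously in $z$. In the parametrizations, the inclusion $\hat H_j(z)\subset\hat H_{j-1}(z)$ is $e_{w_j}$ if $1\le j\le L$, and is $\tau$ otherwise. In either case it is trivial on $\pi_1$.

For $i<j$, define the *window* $X(i,j)$ to be the bundle over $Z$ with fibers
$$\mathrm{int}\,\hat H_i(z)-\hat H_j(z).$$

**6.1.1 Lemma.** *The inclusion $X(i,j)\subset X(i-1,j+m)$ is fiberwise homotopic to a map that factors through a section.*

*Proof.* Use the parametrization to identify $\mathrm{int}\,\hat H_{i-1}(z)$ with a fixed manifold, and let $\tilde O$ be its universal cover. This is contractible. For $l\ge i$, the preimage of $\hat H_l(z)$ in $\tilde O$ is a disjoint union of copies of $\hat H_l(z)$.

For $l\ge j$, let $V_l$ be the bundle of complements of these preimages. A fixed point near the top of the half-space, far from $Y$, gives a base section of all the $V_l$. The inclusion in the lemma factors as
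$$X(i,j)\to V_j\subset V_{j+1}\subset\dots\subset V_{j+m}\to X(i-1,j+m).$$
The first map uses a preferred lift of $\hat H_i(z)$, and the last is the covering projection. It remains to contract $V_j\to V_{j+m}$.

*Step 1: each inclusion $V_l\subset V_{l+1}$ has fiberwise nullhomotopic suspension.*

Let $\tilde O_l$ be the complement in $\tilde O$ of the lifted half-spaces of $\hat H_l$. It is contractible and independent of $z$. The fiber of $V_l$ is obtained from $\tilde O_l$ by removing the lifted handles. These are neighborhoods of properly embedded arcs of codimension at least 3, so the fiber is simply connected.

The fiberwise suspension of $V_l$ is equivalent to the cofiber of $V_l\to Z\times\tilde O_l$. This is the trivial bundle whose fiber is a wedge of $(n-1)$-spheres, one for each lifted handle. The sphere for a handle is represented by its cocore.

The map to the next cofiber collapses a cocore onto its intersections with the next handles. This map is independent of $z$, because $\beta_w$ vanishes on passages through arches. Its degree on each sphere is either zero or the exponent sum of an arch letter in one of the words of 3.2.1. Those exponent sums are zero as well. So the map of wedges is nullhomotopic.

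*Step 2: connectivity doubles at each inclusion.*

Suppose $V_l\to V_{j+m}$ factors, up to pointed fiberwise homotopy, through a fibration $F_r$ with $r$-connected fibers. To start, take $l=j+m$ and $r=1$.

By Step 1, the composite of $V_{l-1}\to V_l\to F_r$ with the fiberwise suspension map $F_r\to\Omega\Sigma F_r$ is nullhomotopic. So $V_{l-1}\to F_r$ lifts to the fiberwise homotopy fiber of the suspension map. By the Freudenthal theorem this has $2r$-connected fibers.

After $m$ steps, $V_j\to V_{j+m}$ factors through a fibration with $2^m$-connected fibers. The total space of $V_j$ is a manifold of dimension $\dim Z+n\le2^m$. Obstruction theory now deforms the map fiberwise to the base section. ∎

### 6.2 Preimages of balls

For $S\subset\mathbb R^n$, write $f^{-1}S=\{(z,x)\mid f_z(x)\in S\}$.

**6.2.1 Lemma.** *If $r\ge m$, the preimage of any ball of radius $r$ contracts fiberwise to a section, inside the preimage of a concentric ball of radius $O(r)$.*

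*Proof.* If the ball misses $Y$, its preimage is the product of $Z$ with the ball, and there is nothing to prove.

Otherwise, since $f_z$ is within 4 of $\Phi^{-1}$, the preimage lies in a window $X(i,j)$ with $j-i=O(r)$. It also lies in a solid cylinder of radius $O(r)$ about the $t$ axis. We take the cylinder large enough to contain $H$ in its interior.

Apply 6.1.1, and compose the contraction with the radial retraction onto the cylinder. This retraction preserves windows, because it preserves $t$ and moves only points far from $H$. The image under $f$ of the part of $X(i-1,j+m)$ in the cylinder has diameter $O(r+m)$. ∎

Consequently, for any space $X'$ over $Z$, a fiberwise map of $X'\times S^{d-1}$ into the first preimage extends to a fiberwise map of $X'\times D^d$ into the second.

### 6.3 Proof of Proposition 6.0.1

This is the usual induction for maps with controlled contractible point inverses. The induction is over the skeleta of the target, so the number of steps depends only on $n$.

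Triangulate $\mathbb R^n$ with simplices of diameter at most $m$. On simplices at distance greater than $m$ from $Y$, put $g_z=\mathrm{id}$. Extend $g$ over the remaining simplices by induction, using 6.2.1. Then $f_zg_z$ is within $O(m)$ of the identity, and the linear homotopy serves as the first homotopy.

For the second, let $\mathrm{St}\,\sigma$ be the closed star of a simplex $\sigma$. We construct maps
$$h_\sigma\colon f^{-1}(\mathrm{St}\,\sigma)\times\sigma\times[0,1]\to\mathbb R^n$$
that are compatible with passage to faces and satisfy
$$h_\sigma(z,x,y,0)=x,\qquad h_\sigma(z,x,y,1)=g_z(y).$$
We also require that $f_zh_\sigma$ stay within $O(m)$ of $\sigma$.

For simplices at distance greater than $m$ from $Y$, use the linear homotopy from $x$ to $y$. For the others, the map is already given on the boundary sphere of $\sigma\times[0,1]$, because the star of a face contains $\mathrm{St}\,\sigma$. It extends by 6.2.1.

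Finally, for $f_z(x)\in\sigma$, the formula $s\mapsto h_\sigma(z,x,f_z(x),s)$ defines the required homotopy from the identity to $g_zf_z$. It is stationary far from $Y$. ∎

## 7. General manifolds and fibrations

### 7.1 Proof of Theorem 2.2.1

Rescale $J$ to $I^n$, and write $f^L$ for the resulting family over $Z_L$. For large $L$ it has the following properties.

- It is supported in $\frac12I^n$.
- Each of its maps is within $2/L$ of a homeomorphism supported in $\frac12I^n$.
- It is a sliced $O(L^{-1}\log L)$-equivalence, with all data supported in $I^n$.
- No family in $\mathrm{Homeo}_\partial(I^n)$ is within $1/8$ of it.

Embed $2I^n$ in the interior of $M$, and extend everything by the identity. By uniform continuity of the embedding, conclusions (1) and (2) hold once $L$ is large.

For (3) we use [Edwards-Kirby, Theorem 5.1]. Let $U$ be a neighborhood in $M$ of a compact set $C_0$. The theorem gives a deformation of the embeddings $U\to M$ near the inclusion to embeddings that are the identity on $C_0$. The deformation is continuous in the embedding, fixes the inclusion, and changes nothing outside a compact subset of $U$.

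Take $C_0=\partial I^n$, and let $U$ be the open shell between $\frac34I^n$ and $\frac32I^n$. Suppose $G$ is a family of homeomorphisms of $M$ within $\epsilon$ of $f^L$. On $U$ it is within $\epsilon$ of the inclusion. For small $\epsilon$ the deformation gives a family $G'$ that fixes $\partial I^n$, agrees with $G$ outside $U$, and is close to the identity on $U$.

If $\epsilon$ is small enough, independently of $L$, then $G'|I^n$ is a family in $\mathrm{Homeo}_\partial(I^n)$ within $1/8$ of $f^L$. There is no such family. ∎

### 7.2 Proof of Theorem 2.4.1

**7.2.1 The space $E$.** Choose a point $\infty\in Q$, and disjoint open sets $O_L\subset Q-\infty$, for large $L$, that converge to it. Choose them so that $O_L$ contains a copy of $Z_L$ and has a retraction $r_L\colon O_L\to Z_L$. Let $s_L\colon O_L\to[0,1]$ have compact support and equal 1 on $Z_L$.

For $a\in O_L$, put
$$f_a=\big(f^L_{r_L(a)}\big)^{(s_L(a))},$$
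using the Alexander isotopy in $I^n\subset M$. For all other $a$, put $f_a=\mathrm{id}$. Treat the inverses $g_a$, and the homotopies $h_a$ from the identity to $g_af_a$, in the same way. These data are continuous on $Q-\infty$.

As $a\to\infty$, the following three quantities tend to zero:

- the distance from $f_a$ to $\mathrm{Homeo}(M)$;
- the distance $d(f_ag_a,\mathrm{id})$;
- the maximal diameter of the tracks of $f_ah_a$.

Fix an embedding $j\colon M\to\mathbb R^N$. Let $E$ be the set $Q\times M$, topologized by the injection
$$(a,x)\mapsto\big(a,\ f_a(x),\ d(a,\infty)\,j(x)\big)\in Q\times M\times\mathbb R^N .$$
Over $Q-\infty$ this is the product topology. A sequence $(a_k,x_k)$ converges to $(\infty,x)$ exactly when $a_k\to\infty$ and $f_{a_k}(x_k)\to x$. It follows that $E$ is compact and that all fibers of $E\to Q$ are copies of $M$.

If $G$ is a homeomorphism near $f_a$, then $y\mapsto(a,G^{-1}y)$ is a small homeomorphism from the fiber over $\infty$ to the fiber over $a$. So $E\to Q$ is completely regular.

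**7.2.2 It is not locally trivial.** A trivialization near $\infty$ can be normalized to be the identity on the fiber over $\infty$. It then has the form $(a,y)\mapsto(a,k_a(y))$. Here $k_a$ is a homeomorphism, continuous in $a$ for $a\ne\infty$, and $f_ak_a\to\mathrm{id}$ uniformly as $a\to\infty$.

For large $L$, the restriction of $k^{-1}$ to $Z_L$ is then a family of homeomorphisms within $\epsilon$ of $f^L$. This contradicts 7.1.

**7.2.3 It is a Hurewicz fibration.** We construct a lifting function. First choose a continuous function $\rho$, with values in $(0,1]$, on the space of paths $\omega$ in $Q$ with $\omega(0)\ne\infty$. We require that for $0\le u\le\rho(\omega)$,
$$d(\omega(u),\omega(0))\le\tfrac12d(\omega(0),\infty),\qquad
d(f_{\omega(u)},f_{\omega(0)})\le d(\omega(0),\infty).$$
A small constant works locally, and the condition persists when $\rho$ is decreased. So a partition of unity gives such a function. Put $\rho(\omega)=0$ when $\omega(0)=\infty$.

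The lift of $\omega$ starting at $(\omega(0),x)$ is defined by
$$u\longmapsto
\begin{cases}
\big(\omega(u),\ h_{\omega(u)}(x,u/\rho)\big),&u<\rho,\\[2pt]
\big(\omega(u),\ g_{\omega(u)}f_{\omega(\rho)}(x)\big),&u\ge\rho .
\end{cases}$$
The two formulas match at $u=\rho$.

The map $Q\times M\to E$ given by $(a,y)\mapsto(a,g_a(y))$ is continuous, because $d(f_ag_a,\mathrm{id})\to0$. The point $f_{\omega(\rho)}(x)$ depends continuously on the starting point and the path, by the second condition on $\rho$. So the second formula is continuous.

The first formula is clearly continuous when $\omega(0)\ne\infty$. Suppose the starting points converge to $(\infty,y)$. On the interval $u\le\rho$ the paths converge to $\infty$, and the control on $h$ shows that the lifts converge to $(\infty,y)$. This agrees with the value given by the second formula. So the lifting function is continuous, and the proof is complete. ∎

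## References

**Bar-Natan, D.** On the Vassiliev knot invariants. *Topology* 34 (1995), 423–472.

**Cattaneo, A. S.; Cotta-Ramusino, P.; Longoni, R.** Configuration spaces and Vassiliev classes in any dimension. *Algebr. Geom. Topol.* 2 (2002), 949–1000.

**Černavskii, A. V.** Local contractibility of the group of homeomorphisms of a manifold. *Mat. Sb.* 79 (1969), 307–356.

**Chapman, T. A.; Ferry, S.** Approximating homotopy equivalences by homeomorphisms. *Amer. J. Math.* 101 (1979), 583–607.

**Dranishnikov, A.** On some problems related to the Hilbert–Smith conjecture. arXiv:1504.07277.

**Dyer, E.; Hamstrom, M.-E.** Completely regular mappings. *Fund. Math.* 45 (1958), 103–118.

**Edwards, R. D.; Kirby, R. C.** Deformations of spaces of imbeddings. *Ann. of Math.* 93 (1971), 63–88.

**Goodwillie, T. G.; Klein, J. R.** Multiple disjunction for spaces of smooth embeddings. *J. Topol.* 8 (2015), 651–674.

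**Goodwillie, T. G.; Weiss, M.** Embeddings from the point of view of immersion theory, Part II. *Geom. Topol.* 3 (1999), 103–118.

**Hughes, C. B.** Approximate fibrations on topological manifolds. *Michigan Math. J.* 32 (1985), 167–183.

**Knudsen, B.; Kupers, A.** Embedding calculus and smooth structures. *Geom. Topol.* 28 (2024).

**Koytcheff, R.; Munson, B. A.; Volić, I.** Configuration space integrals and the cohomology of the space of homotopy string links. *J. Knot Theory Ramifications* 22 (2013); arXiv:1109.0056.

**Michael, E.** Uniform AR's and ANR's. *Compositio Math.* 39 (1979), 129–139.

**Quinn, F.**
1. Ends of maps. II. *Invent. Math.* 68 (1982), 353–424.
2. Controlled K-theory I: Basic theory. arXiv preprint, 2004.

**Sergeev, A. N.** The tensor algebra of the identity representation as a module over the Lie superalgebras $GL(n,m)$ and $Q(n)$. *Mat. Sb.* 123 (1984), 422–430.

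**Toruńczyk, H.; West, J.** Fibrations and bundles with Hilbert cube manifold fibers. *Mem. Amer. Math. Soc.* 406 (1989).

**Watanabe, T.** On Kontsevich's characteristic classes for higher-dimensional sphere bundles II: Higher classes. *J. Topol.* 2 (2009), 624–660.
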